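\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\diam}{{\rm diam}}
\newcommand{\cost}{{\rm cost}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{{\cal P}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}{Definition}

\title{Covering a Metric by $k$ Trees with Distortion $n^{\Theta(1/k^2)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em tree cover} of a metric space $(X,d)$ with distortion $\beta$ is a collection of trees that never contract distances, such that every pair of points is stretched by at most $\beta$ in one of them. It is a {\em Ramsey} cover if every point has one tree that works for all the pairs containing it.

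The problem of finding the best distortion that $k$ trees can guarantee for $n$-point metrics goes back to Bartal, Fandina and Neiman \cite{BFN22}, who built Ramsey covers with distortion $O(n^{1/k}\log^{1-1/k}n)$. Topological arguments have since given lower bounds of the form $n^{\Omega(1/k^2)}$, and the upper bound was recently improved in \cite{PPT26}.

We show that every $n$-point metric has a cover by $k$ ultrametrics with distortion $O(k^2)\cdot n^{O(1/k^2)}$. Hence the optimal distortion is $n^{\Theta(1/k^2)}$, for all $k$ up to a constant multiple of $\sqrt{\log n/\log\log n}$. For two and three trees we obtain distortion $O(n^{1/2})$ and $O(n^{1/4})$, and for Ramsey covers with $k$ trees we obtain $32k\cdot n^{1/k}$. These three bounds are tight up to constant factors (the last one for every fixed $k$). We also determine the prioritized distortions $\alpha(\cdot)$ that Ramsey covers with $k$ trees can provide: up to a constant factor, they are exactly those with $\sum_j\alpha(j)^{-k}<\infty$.

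All the upper bounds come from one deterministic lemma, which adapts the idea of Elkin and Neiman \cite{EN19} of expressing the priority of a point by its number of copies.
\end{abstract}

\section{Introduction}

Let $(X,d)$ be a metric space with $n\ge2$ points. An edge-weighted tree $T$ whose vertex set contains $X$ is {\em dominating} if $d_T(x,x')\ge d(x,x')$ for all $x,x'\in X$. Dominating trees $T_1,\ldots,T_k$ form a {\em tree cover} with {\em distortion} $\beta$ if $\min_t d_{T_t}(x,x')\le\beta\cdot d(x,x')$ for every pair $x,x'$. We say that $T$ {\em serves} the point $x$ with distortion $\beta$ if $d_T(x,x')\le\beta\cdot d(x,x')$ for every $x'\in X$. In a {\em Ramsey cover}, each point is served by one of the trees, called its {\em home}.\footnote{All the trees we construct are {\em ultrametrics}, i.e., metrics $U$ with $U(x,z)\le\max\{U(x,y),U(y,z)\}$. A finite ultrametric is the metric on the leaves of a weighted tree. The vertices outside $X$ can be removed at the price of a factor $8$ in the distortion \cite{Gup01}. The lower bounds hold for arbitrary dominating trees.}

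Tree covers reduce questions about distances to a few instances of the same question on a tree, and they are a standard tool for spanners, routing and distance oracles \cite{ADMSS95,MN07,BFN22}. A constant number of trees gives constant distortion for Euclidean spaces of fixed dimension, and for doubling and planar metrics \cite{ADMSS95,BFN22,CCLMST23}. For general metrics, one tree gives distortion $\Theta(n)$ \cite{RR98}, while $O(t\cdot n^{1/t})$ trees give distortion $O(t)$ \cite{MN07}. The basic problem is what happens between these extremes: {\em what is the least distortion $D(n,k)$ that $k$ trees guarantee for all $n$-point metrics?}

Bartal, Fandina and Neiman \cite{BFN22} constructed Ramsey covers with distortion $O(n^{1/k}\log^{1-1/k}n)$, and showed that Ramsey covers need distortion $\Omega(n^{1/k})$. For ordinary covers their lower bound was only $\Omega(\log_k n)$. Chen, Tan and Xu \cite{CTX26} used antipodal symmetry to prove $D(n,k)=\Omega_k(n^{1/2^{k-1}})$. Chen, Huang, Tan and Xu \cite{CHTX26} passed to cyclic symmetry, and raised the exponent to order $1/k^2$. The work closest to ours is that of Petruschka, Petruschka and Tzalik \cite{PPT26}. They turn a given Ramsey cover into an ordinary cover with fewer trees, and in this way obtain almost tight bounds, such as $D(n,3)=O(n^{1/4}\log^{3/4}n)$.\footnote{The full texts of \cite{CHTX26,PPT26} were not available to us. We therefore quote only the three-tree bound of \cite{PPT26}, and the novelty of the exponent in \eqref{eq:main} is asserted to the best of our knowledge. No proof below depends on these papers.}

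Our main result (Theorem~\ref{thm:cover}) is that for all $n$ and $k$,
\begin{equation}\label{eq:main}
D(n,k)=O\left(k^2\cdot n^{128/k^2}\right)~.
\end{equation}
As $k\to\infty$, the constant $128$ can be replaced by $32+o(1)$. In the other direction, $D(n,k)\ge n^{1/(2k^2)}/(48k)$ (Theorem~\ref{thm:lower}). This is the bound of \cite{CHTX26} with an explicit dependence on $k$, and we include a proof. So for an absolute constant $c>0$,
\[
D(n,k)=n^{\Theta(1/k^2)}\qquad\text{for all }1\le k\le c\sqrt{\log n/\log\log n}~.
\]
Also, by \eqref{eq:main}, $\lceil\sqrt{\log n}\,\rceil$ trees already give distortion $O(\log n)$. We do not determine the leading constant in the exponent. For large $k$ it lies between $1-o(1)$ and $32+o(1)$.

Our second result (Theorem~\ref{thm:ramsey}) is a Ramsey cover with $k$ trees and distortion $32k\cdot n^{1/k}$. It improves on \cite{BFN22} whenever $2\le k=o(\log n)$, and it matches their lower bound for every fixed $k$. With the lower bound of \cite{CTX26}, it also gives the exact orders for two and three trees (Theorem~\ref{thm:three}):
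\[
D(n,2)=\Theta(n^{1/2})~,\qquad D(n,3)=\Theta(n^{1/4})~.
\]

Our third result concerns priorities. Given an ordering $x_1,\ldots,x_n$ of $X$, a Ramsey cover has {\em prioritized distortion} $\alpha(\cdot)$ if each $x_j$ is served by its home with distortion $\alpha(j)$. For a single tree, distortion $O(\alpha(\cdot))$ is achievable exactly when $\sum_j1/\alpha(j)$ converges \cite{EFN15}, and the tree can be taken to be an ultrametric \cite{EN19}. We show (Theorem~\ref{thm:priority}) that for $k$ trees the criterion is
\begin{equation}\label{eq:criterion}
\sum_{j=1}^\infty\frac1{\alpha(j)^k}<\infty~.
\end{equation}

\subsection{Technical Overview}

\paragraph{Priorities as copies.}
Elkin and Neiman \cite{EN19} obtain a prioritized embedding into $\ell_\infty$ by replacing each important point with many copies of itself. A ball around such a point is heavy from the start, so it has little room left to grow, and a ball-growing argument ends after fewer steps. We use this device, but we let the construction decide which points are important. Whenever a partition cuts close to a point, we multiply the number of its copies by $L+1$, for a parameter $L$. The partitions are chosen so that the number of copies in a slowly shrinking ball around {\em any} point never increases. This number starts at $n$, so no point is cut more than $\log n/\log(L+1)$ times, counting all the trees and all the scales together.

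To keep this invariant for all balls at once, we take a partition whose boundary is locally cheapest. Its boundary inside a ball can always be traded for a sphere around that ball. Thus the copies created inside the ball are paid for by the annulus that the ball loses when it shrinks. This exchange argument is a discrete version of the minimal separator argument of Papasoglu \cite{Pap20} for Urysohn width, which in turn follows Guth \cite{Gut10}. Reweighting the objects that were cut is familiar from \cite{Wel88}, and padding radii that depend on the priority appear in the single-tree construction of \cite{EN19}.

\paragraph{Many homes for every point.}
We build $N=\Theta(k^2)$ ultrametrics, so that every point is served by all but a small constant fraction of them. (Ostrand's covers in dimension theory \cite{Ost65} have a similar redundancy.) We then merge them into $k$ ultrametrics. That Ramsey trees can be compressed into fewer trees was shown in \cite{PPT26}. What we add is the use of redundancy.

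Each point has $k$ {\em slots}, and in each slot it joins one of the $N$ ultrametrics. The $t$-th merged tree is the disjoint union of the groups formed in slot $t$. As in a grid quorum system \cite{Mae85}, we arrange the ultrametrics in $\Theta(k)$ rows. Every point belongs to one row, and joins all the ultrametrics of that row. In each earlier row it joins a single ultrametric, one that serves its nearest neighbor among the points of that row. The difficulty is that these $\Theta(k)$ choices must fall in distinct slots. If the neighbor had only one home, there would be no freedom to arrange this. In our construction it has $\Omega(k)$ homes in the row, and a greedy choice succeeds.

\section{Ramsey Covers via Copies of Points}\label{sec:ramsey}

Let $B(v,r)=\{x\in X: d(v,x)\le r\}$ and $\Delta=\diam(X)$. We think of a weight function $w:X\to(0,\infty)$ as the number of copies of each point, and write $w(A)=\sum_{x\in A}w(x)$. Throughout this section we fix a function $L:X\to[1,\infty)$. It is a constant in all our applications, except for the one in Section~\ref{sec:priority}.

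\subsection{Stable Partitions}

Fix weights $w$ and radii $0<r<R$, and define
\[
g(x)=\frac{R-r}{4L(x)}~.
\]
A partition $\cP$ of $X$ {\em cuts} the point $x$ if $B(x,g(x))$ is not contained in a single cluster. Let $\cost(\cP)$ be the sum of $L(x)w(x)$ over the points $x$ cut by $\cP$. {\em Carving} a ball $Q=B(v,\rho)$ out of $\cP$ means removing the points of $Q$ from their clusters, and making $Q$ a new cluster.

\begin{definition}
A partition is {\em stable} if its clusters have diameter at most $2R$, and no carving of a ball of radius at most $R$ lowers its cost.
\end{definition}

A stable partition exists: start from singletons, and carve balls of radius at most $R$ as long as this lowers the cost. The next lemma is the source of all our upper bounds.

\begin{lemma}\label{lem:step}
Let $\cP$ be stable. Put $w'(x)=(1+L(x))\cdot w(x)$ if $\cP$ cuts $x$, and $w'(x)=w(x)$ otherwise. Then for every $v\in X$,
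\[
w'(B(v,r))\le w(B(v,R))~.
\]
\end{lemma}
\begin{proof}
Fix $v$ and let $W=R-r$, so that $g(x)\le W/4$ for all $x$. Take any $\rho\in[r+W/4,R-W/4]$, and let $\cP'$ be obtained by carving $Q=B(v,\rho)$ out of $\cP$. There are three kinds of points.
\begin{enumerate}
\item If $d(v,x)\le\rho-g(x)$, then $B(x,g(x))\subseteq Q$, so $\cP'$ does not cut $x$. All the points of $B(v,r)$ are of this kind.
\item If $d(v,x)>\rho+g(x)$, then $B(x,g(x))$ is disjoint from $Q$, so $\cP'$ cuts $x$ if and only if $\cP$ does.
\item Let $Z_\rho$ be the set of the remaining points. Note that $Z_\rho\subseteq B(v,R)\setminus B(v,r)$.
\end{enumerate}
Let $C$ be the set of points of $B(v,r)$ that are cut by $\cP$. Since $\cost(\cP')\ge\cost(\cP)$, we have
\begin{equation}\label{eq:exchange}
\sum_{x\in C}L(x)w(x)\le\sum_{x\in Z_\rho}L(x)w(x)~.
\end{equation}
Now choose $\rho$ uniformly in its interval, which has length $W/2$. A point $x$ lies in $Z_\rho$ only if $|\rho-d(v,x)|\le g(x)$, and this has probability at most $2g(x)/(W/2)=1/L(x)$. Taking expectations in \eqref{eq:exchange},
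\[
w'(B(v,r))-w(B(v,r))=\sum_{x\in C}L(x)w(x)\le w(B(v,R)\setminus B(v,r))~.\qedhere
\]
\end{proof}

\subsection{Redundant Ramsey Covers}

We now apply Lemma~\ref{lem:step} along a slowly decreasing sequence of radii, and distribute the resulting partitions among $N$ ultrametrics in cyclic order.

\begin{lemma}\label{lem:main}
For every integer $N\ge1$ and every $w_0:X\to(0,\infty)$ there are dominating ultrametrics $U_1,\ldots,U_N$ on $X$ with the following property. If $f(x)$ is the number of indices $i$ such that $U_i$ does not serve $x$ with distortion $32N\cdot L(x)$, then
\[
(1+L(x))^{f(x)}\le\frac{w_0(X)}{w_0(x)}\qquad\text{for every }x\in X~.
\]
\end{lemma}
\begin{proof}
Let $R_s=\Delta\cdot2^{-s/N}$, and choose $S\ge N$ so that $2R_{S-N}$ is less than the smallest positive distance in $X$. For $s=1,\ldots,S$, let $\cP_s$ be a stable partition for the weights $w_{s-1}$ and the radii $r=R_s$, $R=R_{s-1}$. Let $w_s$ be the weights $w'$ of Lemma~\ref{lem:step}. The last $N$ partitions consist of singletons. For $x\ne y$ define
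\[
U_i(x,y)=4R_{s-1}~,\quad\text{where $s$ is the least index with $s\equiv i\!\!\pmod N$ such that $\cP_s$ separates $x,y$.}
\]
A partition that separates $x$ from $z$ must separate $y$ from one of them, so $U_i$ is an ultrametric.

\paragraph{Domination.}
Let $s$ be the index that defines $U_i(x,y)$. If $s\le N$, then $4R_{s-1}\ge2\Delta$. Otherwise $x$ and $y$ share a cluster of $\cP_{s-N}$, and so $d(x,y)\le2R_{s-N-1}=4R_{s-1}$.

\paragraph{Distortion.}
Suppose that no partition $\cP_s$ with $s\equiv i\pmod N$ cuts $x$. Let $y\ne x$, and let $s$ define $U_i(x,y)$. As $\cP_s$ separates $y$ from $x$ without cutting $x$,
\[
d(x,y)>\frac{R_{s-1}-R_s}{4L(x)}\ge\frac{R_{s-1}}{8N\cdot L(x)}=\frac{U_i(x,y)}{32N\cdot L(x)}~.
\]
(We used that $1-2^{-u}\ge u/2$ for $0\le u\le1$.) Hence $U_i$ serves $x$. It follows that $x$ is cut by at least $f(x)$ of the partitions.

\paragraph{Counting copies.}
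Each cut multiplies the weight of $x$ by $1+L(x)$. Applying Lemma~\ref{lem:step} with $v=x$ in every step, we get
\[
(1+L(x))^{f(x)}\cdot w_0(x)\le w_S(B(x,R_S))\le w_{S-1}(B(x,R_{S-1}))\le\cdots\le w_0(B(x,R_0))=w_0(X)~.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:redundant}
For all integers $N,K\ge1$, every $n$-point metric has $N$ dominating ultrametrics such that each point is served with distortion $32N\cdot n^{1/K}$ by all but at most $K-1$ of them.
\end{corollary}
\begin{proof}
Take $w_0\equiv1$ and $L\equiv\lfloor n^{1/K}\rfloor$. Then $(1+L)^K>n$, so $f(x)<K$.
\end{proof}

In this corollary all the weights are integers bounded by $n$, so all the costs are integers bounded by $n^3$. Each stable partition is therefore reached after at most $n^3$ carvings, and there are at most $n^2$ balls to try each time. So the construction is deterministic, and takes time polynomial in $n$, $N$ and the logarithm of the aspect ratio.

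The case $N=K=k$ is our bound for Ramsey covers.

\begin{theorem}\label{thm:ramsey}
For every integer $k\ge1$, every $n$-point metric has a Ramsey cover by $k$ ultrametrics with distortion $32k\cdot n^{1/k}$.
\end{theorem}

\section{Tree Covers of Arbitrary Metrics}\label{sec:cover}

\subsection{Merging Ultrametrics}

Suppose we are given some dominating ultrametrics on $X$, and each point {\em joins} at most one of them. The {\em merge} defined by these choices is the following distance function, for $x\ne x'$:
\[
V(x,x')=\left\{\begin{array}{ll}\min\{U(x,x'),\Delta\}&\text{if $x$ and $x'$ join the same ultrametric $U$,}\\ \Delta&\text{otherwise.}\end{array}\right.
\]
The second part of the next claim is the usual extension through a nearby terminal (see, e.g., \cite{MN07}).

\begin{claim}\label{claim:merge}
The merge $V$ is a dominating ultrametric. Suppose that $x$ and $x'$ both join $U$, and that $U$ serves with distortion $\beta$ some point $y$ with $d(x,y)\le d(x,x')$. Then $V(x,x')\le2\beta\cdot d(x,x')$.
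\end{claim}
\begin{proof}
Both $U(x,x')$ and $\Delta$ are at least $d(x,x')$, so $V$ is dominating. If three distinct points join the same ultrametric, they inherit the ultrametric inequality from it. Otherwise two of their three distances equal $\Delta$, and the third is at most $\Delta$. For the second part, note that $d(x',y)\le2d(x,x')$, and so
\[
V(x,x')\le U(x,x')\le\max\{U(y,x),U(y,x')\}\le2\beta\cdot d(x,x')~.\qedhere
\]
\end{proof}

The point $y$ need not join $U$, and it may be $x$ itself. To build a cover with $k$ trees, we let every point make a separate choice in each slot $t\in[k]=\{1,\ldots,k\}$, and we let $V_t$ be the merge defined by the choices in slot $t$.

\subsection{Covers with $k$ Trees}

We need many sets of slots, each of which is far from being contained in any other.

\begin{claim}\label{claim:sets}
For every $k\ge8$ there are an integer $m$ with $k/8<m\le k/4$, and sets $P_1,\ldots,P_m\subseteq[k]$, such that $|P_b\setminus P_a|\ge m$ for all $a\ne b$. As $k\to\infty$ one can take $m=(1/4-o(1))k$.
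\end{claim}
\begin{proof}
Let $2^s\le k<2^{s+1}$ and $m=2^{s-2}$. Identify $2^s$ of the slots with $\mathbb{F}_2^s$, choose distinct nonzero vectors $e_1,\ldots,e_m\in\mathbb{F}_2^s$, and put $P_b=\{t:\langle e_b,t\rangle=1\}$. Any two of these vectors are linearly independent, so $|P_b\setminus P_a|=2^{s-2}$.

For large $k$, let $m=\lfloor k/4-\sqrt{k\ln k}\rfloor$, and take independent uniformly random subsets of $[k]$. By Hoeffding's inequality, each ordered pair violates the condition with probability at most $k^{-2}$, and there are fewer than $k^2$ pairs.
\end{proof}

\paragraph{Construction.}
Let $k\ge8$, and fix sets as in Claim~\ref{claim:sets}. Since $m\ge2$, each of them has at least $m$ elements. Apply Corollary~\ref{cor:redundant} with
\[
N=\sum_{b=1}^m|P_b|\le k^2/4\qquad\text{and}\qquad K=1+2+\cdots+m~.
\]
Let $\beta=32N\cdot n^{1/K}$. In the rest of this subsection, ``serves'' means ``serves with distortion $\beta$''. Index the $N$ ultrametrics as $U_{b,t}$, where $b\in[m]$ and $t\in P_b$, and call $\{U_{b,t}\}_{t\in P_b}$ the $b$-th {\em row}. The ultrametric $U_{b,t}$ will be joined only in slot $t$.

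The {\em level} of a point is the least $b$ such that at most $b-1$ ultrametrics of row $b$ fail to serve it. Such a $b$ exists, as otherwise at least $K$ ultrametrics would fail to serve the point. Let $Y_b$ be the set of points of level $b$. A point $x\in Y_a$ fills its slots as follows.
\begin{enumerate}
\item In every slot $t\in P_a$, it joins $U_{a,t}$.
\item For $b=a-1,a-2,\ldots,1$, in this order, if $Y_b\ne\emptyset$: let $y$ be a point of $Y_b$ nearest to $x$. Pick a slot $t\in P_b$ that $x$ has not filled yet, such that $U_{b,t}$ serves $y$. In slot $t$, the point $x$ joins $U_{b,t}$.
\end{enumerate}
The other slots of $x$ stay empty. The cover consists of the merges $V_1,\ldots,V_k$.

\paragraph{Analysis.}
We first check that step 2 can always be carried out. Consider the iteration for $b$. At least $m$ slots of $P_b$ lie outside $P_a$, and so were not filled in step 1. The previous iterations filled at most $a-1-b$ of them. Since $y\in Y_b$, there are at most $b-1$ slots $t\in P_b$ for which $U_{b,t}$ does not serve $y$. The number of excluded slots in $P_b\setminus P_a$ is thus at most
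\[
(a-1-b)+(b-1)=a-2<m~,
\]
and a suitable slot remains.

Now fix distinct points $x\in Y_a$ and $x'\in Y_b$, with $b\le a$. Suppose first that $b=a$. Since $|P_a|\ge m>a-1$, some $U_{a,t}$ serves $x$, and both points join it in slot $t$. Claim~\ref{claim:merge} applies with $y=x$.

Suppose next that $b<a$, and let $y$ and $t$ be the point and the slot that $x$ picked in the iteration for $b$. Since $t\in P_b$, the point $x'$ also joins $U_{b,t}$ in slot $t$. Since $x'\in Y_b$, we have $d(x,y)\le d(x,x')$, and Claim~\ref{claim:merge} applies again.

In both cases $V_t(x,x')\le2\beta\cdot d(x,x')$. As $K>m^2/2$, the distortion is at most $16k^2\cdot n^{2/m^2}$. For $k<8$ we have $1/k\le128/k^2$, and we use Theorem~\ref{thm:ramsey} instead. This establishes our main result.

\begin{theorem}\label{thm:cover}
For every integer $k\ge1$, every $n$-point metric has a tree cover by $k$ ultrametrics with distortion at most $32k^2\cdot n^{c_k/k^2}$, where $c_k\le128$ for all $k$, and $c_k\to32$ as $k\to\infty$.
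\end{theorem}

\subsection{Two and Three Trees}

For three trees, four Ramsey trees can be merged directly. The exponent $1/4$ is due to \cite{PPT26}, and our contribution is the removal of the factor $\log^{3/4}n$.

\begin{theorem}\label{thm:three}
Every $n$-point metric has a cover by two ultrametrics with distortion $64n^{1/2}$, and a cover by three ultrametrics with distortion $256n^{1/4}$.
\end{theorem}
\begin{proof}
The first statement is a case of Theorem~\ref{thm:ramsey}. For the second, take a Ramsey cover $U_1,\ldots,U_4$ with distortion $\beta=128n^{1/4}$, assign one home to each point, and let $X_i$ be the set of points with home $U_i$. For $x\in X_2$, let $y(x)$ be a point of $X_3\cup X_4$ nearest to $x$, if this set is nonempty. Fill the slots as follows.
\begin{center}
\begin{tabular}{l|ccc}
&slot 1&slot 2&slot 3\\ \hline
$x\in X_1$&$U_1$&$U_1$&$U_1$\\
$x\in X_2$ with $y(x)\in X_3$&$U_3$&$U_1$&$U_2$\\
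any other $x\in X_2$&$U_1$&$U_4$&$U_2$\\
$x\in X_3\cup X_4$&$U_3$&$U_4$&$U_1$
\end{tabular}
\end{center}
A point of $X_1$ shares $U_1$ with every other point in some slot. Two points of $X_2$ share $U_2$, and two points of $X_3\cup X_4$ share both $U_3$ and $U_4$. In all these cases the pair shares the home of one of its points. Finally, $x\in X_2$ and $x'\in X_3\cup X_4$ share the home of $y(x)$, and $d(x,y(x))\le d(x,x')$. By Claim~\ref{claim:merge} the distortion is at most $2\beta$.
\end{proof}

\section{Lower Bounds for Tree Covers}\label{sec:lower}

This section shows that the bounds of Section~\ref{sec:cover} are tight, in the sense stated in the introduction. The exponents, and the use of antipodal and cyclic symmetry, are due to \cite{CTX26,CHTX26}. We give proofs because we need an explicit dependence on $k$, and because Claim~\ref{claim:labels} is used again in Section~\ref{sec:priority}.

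Let $p$ be a prime. If $p=2$, let $\mathbb{S}^M$ be the unit sphere of $\R^{M+1}$, and let $\omega=-1$. If $p>2$, let $M$ be odd, let $\mathbb{S}^M$ be the unit sphere of $\mathbb{C}^{(M+1)/2}$, and let $\omega=e^{2\pi i/p}$. Multiplication by $\omega$ defines a free action of $\Z_p$ on $\mathbb{S}^M$. We use the following form of the Borsuk--Ulam theorem \cite{Dol83}: {\em if $E$ is a real representation of $\Z_p$ with no nonzero fixed vector and $\dim E\le M$, then every continuous equivariant map $\mathbb{S}^M\to E$ has a zero.}

Write $\bar u$ for the orbit of $u$. The orbits form a metric space under $d(\bar u,\bar v)=\min_j\|u-\omega^jv\|$. Two distinct points of the same orbit are at distance at least $2\sin(\pi/p)\ge4/p$. For a finite set $X$ of orbits, let $\tilde X\subseteq\mathbb{S}^M$ be their union.

\begin{claim}\label{claim:labels}
Let $T$ be a dominating tree for a finite set $X$ of orbits. There is a labeling $\lambda:\tilde X\to\Z_p$ with $\lambda(\omega u)=\lambda(u)+1$, such that $\lambda(u)=\lambda(u')$ whenever $\|u-u'\|\le1/p$ and $d_T(\bar u,\bar u')<1/(2p)$.
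\end{claim}
\begin{proof}
For each vertex $v$ of $T$, let $\pi(v)\in X$ be a point nearest to $v$ in $T$, with $\pi(x)=x$ for $x\in X$. Root $T$, and choose representatives $\sigma(v)\in\pi(v)$ from the top down. The representative of the root is arbitrary, and that of a child is one closest to that of its parent. Then $\|\sigma(v)-\sigma(v')\|=d(\pi(v),\pi(v'))$ for every edge $vv'$.

Let $x,x'\in X$ with $\ell=d_T(x,x')<1/(2p)$. Every vertex $v$ on the path from $x$ to $x'$ satisfies
\[
d(\pi(v),x)\le d_T(\pi(v),x)\le2d_T(v,x)\le2\ell~.
\]
We show by induction along this path that $\|\sigma(v)-\sigma(x)\|\le2\ell$. Suppose this holds for $v$, and let $v'$ be the next vertex. Then $\|\sigma(v')-\sigma(v)\|\le4\ell$, so $\sigma(v')$ is within $6\ell$ of $\sigma(x)$. The orbit $\pi(v')$ also has a point within $2\ell$ of $\sigma(x)$. That point is within $8\ell<4/p$ of $\sigma(v')$, so it equals $\sigma(v')$. This completes the induction, and gives $\|\sigma(x')-\sigma(x)\|<1/p$.

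Define $\lambda$ by $u=\omega^{\lambda(u)}\sigma(\bar u)$. If $u,u'$ are as in the claim, then both $\omega^{\lambda(u)}\sigma(\bar u')$ and $u'$ are within $1/p$ of $u$. They lie in the same orbit, so they coincide, and $\lambda(u')=\lambda(u)$.
\end{proof}

\begin{theorem}[following \cite{CTX26,CHTX26}]\label{thm:lower}
Let $p$ be the least prime greater than $k$, and let $h=\lceil(k(p-1)+1)/2\rceil$. Then
\[
D(n,k)\ge\frac{n^{1/(2h)}}{24p}\ge\frac{n^{1/(2k^2)}}{48k}~,
\]
and $2h=(1+o(1))k^2$ as $k\to\infty$. In addition, $D(n,k)=\Omega_k(n^{1/2^{k-1}})$.
\end{theorem}
\begin{proof}
We begin with an arbitrary prime $p$ and a sphere $\mathbb{S}^M$ as above. Let $X$ be the set of orbits of the points of a $\delta$-net of $\mathbb{S}^M$. Suppose that $T_1,\ldots,T_k$ cover $X$ with distortion $\beta$, where $1\le\beta<1/(8p\delta)$. Let $\lambda_1,\ldots,\lambda_k$ be the labelings given by Claim~\ref{claim:labels}.

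For $z\in\mathbb{S}^M$, let $\mu_z$ be the probability distribution on $\tilde X$ with $\mu_z(u)$ proportional to $\max\{0,2\delta-\|z-u\|\}$. It is continuous in $z$, and $\mu_{\omega z}(\omega u)=\mu_z(u)$. Any $u,u'$ in its support satisfy $\|u-u'\|<4\delta<1/p$, and some tree has $d_{T_t}(\bar u,\bar u')\le4\beta\delta<1/(2p)$. Therefore,
\begin{equation}\label{eq:agree}
\text{any $u,u'$ in the support of $\mu_z$ have $\lambda_t(u)=\lambda_t(u')$ for some $t\in[k]$.}
\end{equation}
We contradict \eqref{eq:agree} for two choices of $p$ and $M$.

\paragraph{Cyclic symmetry.}
Take $p$ and $h$ as in the statement, and $M=2h-1\ge k(p-1)$. The map
\[
z\mapsto\Big(\Pr_{u\sim\mu_z}[\lambda_t(u)=c]-1/p\Big)_{t\in[k],\,c\in\Z_p}
\]
takes values in the sum of $k$ copies of the sum-zero subspace of $\R^p$. It is equivariant for the cyclic shift of the index $c$, which fixes no nonzero vector there. So it vanishes at some $z$. Draw $u,u'$ independently from $\mu_z$. For each $t$, the probability that $\lambda_t(u)=\lambda_t(u')$ is $1/p$. Since $k/p<1$, this contradicts \eqref{eq:agree}.

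For $\delta\le1$ the net can be chosen with at most $(3/\delta)^{2h}$ points. Take $\delta=3n^{-1/(2h)}$. (If this exceeds $1$, the bound is trivial.) Adding points to a metric cannot make it easier to cover, so $D(n,k)\ge1/(8p\delta)$, which is the first inequality. The second follows from $p\le2k$, which gives $h\le k^2$. The estimate for $2h$ follows from $p=(1+o(1))k$.

\paragraph{Antipodal symmetry.}
Take $p=2$ and $M=2^{k-1}$, and write $\Lambda(u)=(\lambda_1(u),\ldots,\lambda_k(u))$. For each $c\in\Z_2^k$ with $c_1=0$, the function
\[
z\mapsto\Pr_{u\sim\mu_z}[\Lambda(u)=c]-\Pr_{u\sim\mu_z}[\Lambda(u)=c+(1,\ldots,1)]
\]
is odd. These $M$ functions have a common zero $z$. The support of $\mu_z$ then contains two points with complementary label vectors, contrary to \eqref{eq:agree}. The net can be chosen with $O_k(\delta^{-M})$ points, which gives the last bound.
\end{proof}

\section{Prioritized Ramsey Covers}\label{sec:priority}

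So far every point started with one copy. If the initial number of copies depends on the priority, as in \cite{EN19}, then Lemma~\ref{lem:main} gives the optimal prioritized distortion.

\begin{theorem}\label{thm:priority}
Let $k\ge1$ be an integer, let $\alpha:\N\to[1,\infty)$ be non-decreasing, and let $A=\sum_{j\ge1}\alpha(j)^{-k}$.
\begin{enumerate}
\item If $A<\infty$, then every finite metric, with any ordering, has a Ramsey cover by $k$ ultrametrics with prioritized distortion $32k\cdot A^{1/k}\cdot\alpha(j)$.
\item If $A=\infty$, then for every $C\ge1$ there is an ordered finite metric that has no Ramsey cover by $k$ trees with prioritized distortion $C\cdot\alpha(j)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For the first part, apply Lemma~\ref{lem:main} with $N=k$, $w_0(x_j)=\alpha(j)^{-k}$ and $L(x_j)=A^{1/k}\alpha(j)$. Note that $L(x_j)\ge1$, because $\alpha(j)^{-k}\le A$. We have
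\[
\frac{w_0(X)}{w_0(x_j)}\le L(x_j)^k<(1+L(x_j))^k~,
\]
so $f(x_j)<k$, and one of the $k$ ultrametrics serves $x_j$ with distortion $32k\cdot L(x_j)$.

For the second part, we use the notation of Section~\ref{sec:lower} with $p=2$ and $M=k$. Let $\delta_j=1/(8C\alpha(j))$. Choose orbits $x_1,x_2,\ldots$ greedily, with $d(x_j,x_i)\ge\delta_i$ for all $i<j$, for as long as possible. Since $\delta_j$ is non-increasing, the open balls of radius $\delta_j/2$ around the $x_j$ are disjoint. Their volumes are $\Omega_k(\delta_j^k)$, and $\sum_j\delta_j^k=\infty$, so the process stops at a finite set $X=\{x_1,\ldots,x_n\}$. For $u\in\tilde X$ with $\bar u=x_j$, put
\[
\varphi_u(z)=\max\{0,\delta_j-\|z-u\|\}~.
\]
Because the process stopped, at every $z\in\mathbb{S}^k$ some $\varphi_u(z)$ is positive.

Suppose that $T_1,\ldots,T_k$ form a Ramsey cover of $X$ with prioritized distortion $C\alpha(\cdot)$, and let $\lambda_t$ be the labelings of Claim~\ref{claim:labels}. Let $H_t$ be the set of $u\in\tilde X$ whose orbit has home $T_t$, and define
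\[
F_t(z)=\sum_{u\in H_t}(-1)^{\lambda_t(u)}\varphi_u(z)~.
\]
These $k$ functions are continuous and odd, so they have a common zero $z$. Choose $t$ such that $\varphi_u(z)>0$ for some $u\in H_t$. Consider any $u,u'\in H_t$ with $\varphi_u(z),\varphi_{u'}(z)>0$, say $\bar u=x_i$ and $\bar u'=x_j$ with $i\le j$. Then $\|u-u'\|<2\delta_i\le1/4$. Since $T_t$ serves $x_i$,
\[
d_{T_t}(x_i,x_j)<C\alpha(i)\cdot2\delta_i=1/4~.
\]
By Claim~\ref{claim:labels}, $\lambda_t(u)=\lambda_t(u')$. Thus all the nonzero terms of $F_t(z)$ have the same sign, and $F_t(z)\ne0$, a contradiction.
\end{proof}

\begin{thebibliography}{CCLMST23}

\bibitem[ADMSS95]{ADMSS95}
S.~Arya, G.~Das, D.~M. Mount, J.~S. Salowe, and M.~Smid.
Euclidean spanners: short, thin, and lanky. In {\em STOC}, 1995.

\bibitem[BFN22]{BFN22}
Y.~Bartal, O.~N. Fandina, and O.~Neiman.
Covering metric spaces by few trees. {\em J. Comput. Syst. Sci.}, 130, 2022.

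\bibitem[CCLMST23]{CCLMST23}
H.-C. Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon, and C.~Than.
Covering planar metrics (and beyond): $O(1)$ trees suffice. In {\em FOCS}, 2023.

\bibitem[CHTX26]{CHTX26}
Y.~Chen, S.~Huang, Z.~Tan, and H.~Xu.
Improved lower bounds on tree covers. arXiv:2607.27264, 2026.

\bibitem[CTX26]{CTX26}
Y.~Chen, Z.~Tan, and H.~Xu.
Lower bounds on tree covers. In {\em ITCS}, 2026.

\bibitem[Dol83]{Dol83}
A.~Dold.
Simple proofs of some Borsuk--Ulam results. {\em Contemp. Math.}, 19, 1983.

\bibitem[EFN15]{EFN15}
M.~Elkin, A.~Filtser, and O.~Neiman.
Prioritized metric structures and embedding. In {\em STOC}, 2015.

\bibitem[EN19]{EN19}
M.~Elkin and O.~Neiman.
Lossless prioritized embeddings. arXiv:1907.06983, 2019.

\bibitem[Gup01]{Gup01}
A.~Gupta.
Steiner points in tree metrics don't (really) help. In {\em SODA}, 2001.

\bibitem[Gut10]{Gut10}
L.~Guth.
Systolic inequalities and minimal hypersurfaces. {\em Geom. Funct. Anal.}, 19, 2010.

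\bibitem[Mae85]{Mae85}
M.~Maekawa.
A $\sqrt N$ algorithm for mutual exclusion in decentralized systems. {\em ACM Trans. Comput. Syst.}, 3, 1985.

\bibitem[MN07]{MN07}
M.~Mendel and A.~Naor.
Ramsey partitions and proximity data structures. {\em J. Eur. Math. Soc.}, 9, 2007.

\bibitem[Ost65]{Ost65}
P.~A. Ostrand.
Dimension of metric spaces and Hilbert's problem 13. {\em Bull. Amer. Math. Soc.}, 71, 1965.

\bibitem[Pap20]{Pap20}
P.~Papasoglu.
Uryson width and volume. {\em Geom. Funct. Anal.}, 30, 2020.

\bibitem[PPT26]{PPT26}
A.~Petruschka, N.~Petruschka, and E.~Tzalik.
Almost tight bounds for tree covers. arXiv:2611.36129, 2026.

\bibitem[RR98]{RR98}
Y.~Rabinovich and R.~Raz.
Lower bounds on the distortion of embedding finite metric spaces in graphs. {\em Discrete Comput. Geom.}, 19, 1998.

\bibitem[Wel88]{Wel88}
E.~Welzl.
Partition trees for triangle counting and other range searching problems. In {\em SoCG}, 1988.

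\end{thebibliography}

\end{document}
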